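\documentclass{article}
\usepackage{amsthm, amssymb, amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\osc}{\operatorname{osc}}
\begin{document}
\title{Relaxation and Delocalization in Nonlinear Schr\"odinger
Equations with Non-Decaying Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
We consider the nonlinear Schr\"odinger equation (NLS) on the line with an
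arbitrary potential whose derivatives are bounded. The linear equation may
have pure point spectrum and no dispersion at all. For a generic
nonlinearity, and after a generic, arbitrarily small, compactly supported
impurity is added to the potential, we prove that every solution bounded in
$H^1$ relaxes to standing waves, locally in space and in time average.
Standing waves are the only almost periodic solutions, and all other
solutions spread almost ballistically along a sequence of times.

The generic set is the same for all realizations of a smooth Anderson
potential, so that the nonlinearity destroys Anderson localization. In a class
of nonlinearities with a cubic leading term we obtain superdiffusive
spreading. For the pure powers $|\psi|^{p-1}\psi$, with $p>3$ not an odd
integer, we prove without any genericity that every smooth datum with a simple
zero spreads.

\section{Introduction}
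This paper concerns the long time behavior of solutions, of any size, of
\begin{equation}\label{NLS}
i\psi_t=-\psi_{xx}+V\psi-f(|\psi|^2)\psi,\qquad x\in\R,\qquad V=W+v .
\end{equation}
Here $W$ is a smooth background potential, which need not decay, and $v$ is
a small impurity supported in a fixed interval. The equation describes light
in an inhomogeneous waveguide, or a Bose--Einstein condensate in a periodic,
quasi-periodic or disordered optical potential. Its simplest solutions are the
\emph{standing waves} $e^{i\omega t}\phi(x)$, $\phi\in H^1$. They include $0$
and the solitons trapped in the wells of $V$.

Gang and Sigal \cite{GS} proved that a slightly displaced trapped soliton
relaxes to equilibrium by radiating its excess energy. They assume that $V$
decays exponentially and impose spectral conditions and a Fermi Golden Rule.
They ask for an extension to more general initial conditions and more general
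potentials. Behind this question stands the conjecture that for a generic
equation \emph{all} bounded solutions relax to standing waves (see
\cite{Ko,Ta}).

For a disordered potential one might expect the opposite. In the Anderson model
\begin{equation}\label{Anderson}
W(x)=\sum_{j\in\mathbb Z}\xi_j\,w(x-j),
\end{equation}
with $0\le w\in C_c^\infty(0,1)$, $w\ne0$, and independent $\xi_j$ with a common
bounded, compactly supported density, the spectrum of $-\partial_x^2+W$ is
almost surely pure point. Wave packets with energies in a bounded interval stay
localized forever \cite{HSS}. Thus no linear wave can carry energy to infinity.
Whether localization survives a nonlinearity is a well-known problem, which
goes back to Fr\"ohlich, Spencer and Wayne \cite{FSW}; see the review
\cite{FKS}.

Our main result is that relaxation takes place for every background $W$,
provided the pair $(v,f)$ is generic in the sense of Baire. We need no
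smallness or symmetry of the data, no sign of $f$, and no spectral or Fermi
Golden Rule condition. We also show that each solution other than a standing
wave satisfies
$$\limsup_{|t|\to\infty}|t|^{-\beta}\int x^2|\psi(t,x)|^2dx=\infty$$
for all $\beta<2$ or all $\beta<3/2$, depending on the class of nonlinearities.
A third theorem gives spreading for explicit power nonlinearities with $v=0$.

The mechanism is the following. A smooth potential is transparent to waves of
large frequency $n$ over distances $n^\nu$, for every $\nu$. Hence a
solution which is statistically stationary, or which spreads slowly, can emit
such waves only with amplitude $O(n^{-\infty})$. On the other hand, put a small
ripple of width $1/n$ into $V$ at a point $x_0$, and another into $f$ at a
level $s_0$. When the level curve $|\psi|^2=s_0$ crosses $x_0$, the two ripples
together emit a wave of frequency $n$ whose amplitude is a fixed power of $n$.
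So level curves cannot move, and this forces $\psi$ to be a standing wave.

We now discuss earlier work. Sigal \cite{Si} showed that coupling to the
continuous spectrum destroys quasi-periodic solutions under generic
perturbations. For asymptotic stability we refer to \cite{BP,SW,GS,Cu}. These
results concern a neighborhood of a given solution and use continuous spectrum.
For large data and decaying potentials, solutions are known to split into a free
wave and a localized or weakly localized part, which is not identified
\cite{Ta,SS}; see \cite{HJW} for the present state of soliton resolution.
Global attraction to standing waves was proved by A.~I. and A.~A. Komech
\cite{KK} for a Klein--Gordon field with a point nonlinearity.

Rigorous work on the nonlinear Anderson model deals mostly with lattices, and
supports localization. Bourgain and Wang \cite{BW} and Liu and Wang \cite{LW}
construct localized quasi-periodic solutions, and Wang and Zhang \cite{WZ}
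prove localization for long times. Numerical work suggests that the second
moment grows like $t^{1/3}$ \cite{FKS}. Our theorems show that both pictures
fail for generic equations in the continuum, where the localization length is
unbounded.

Several ideas below have well-known ancestors. Radiation from a source passing
a grating is the Smith--Purcell effect \cite{SP}. Point sources created by
nonlinear interaction of singularities are used in \cite{KLU}. Destruction of
invariant sets by small, sharply concentrated perturbations goes back to twist
maps \cite{Ma}. Transport bounds are derived from bounds on transfer matrices,
for linear equations, in \cite{DLS}.

The following problems remain open.

(1) Treat analytic nonlinearities, in particular the exactly cubic one. Our
mechanism uses the lack of analyticity of $f(|\psi|^2)\psi$.

(2) Decide when the time average can be removed, and find the rate of
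relaxation.

(3) Extend the results to higher dimensions.

We write $\rho:=|\psi|^2$ and $\langle x\rangle:=(1+x^2)^{1/2}$. A quantity is
\emph{negligible}, or $O(\lambda^{-\infty})$, if it is $O(\lambda^{-N})$ for
every $N$. A set is \emph{residual} if it contains a countable intersection of
open dense sets.

\section{Hamiltonian Structure and Bounded Solutions}\label{sec:setting}
All potentials and nonlinearities are real. Fix any positive numbers
$w_0,w_1,\dots$ and any compact interval $J$ of positive length. We assume
\begin{enumerate}
\item[(VA)] $W\in\W:=\{W\in C^\infty(\R):\ \|W^{(j)}\|_\infty\le w_j
\text{ for all }j\ge0\}$;
\item[(VB)] $v\in\V:=\{v\in C^\infty(\R):\ \operatorname{supp}v\subset J\}$,
a Fr\'echet space in the $C^\infty$ topology.
\end{enumerate}
For suitable $w_j$ the set $\W$ contains all realizations of \eqref{Anderson}.
The nonlinearity belongs to a Fr\'echet space $\F$ of one of two kinds.
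\begin{enumerate}
\item[(fA)] $\F=\F_\infty:=\{f\in C^\infty([0,\infty)):f(0)=0\}$, with
$C^\infty$ convergence on compact sets.
\item[(fB)] Either $\F$ consists of the $f\in\F_\infty$ which vanish to
infinite order at $0$, with the same topology, or
$$\F=\{f\in C^\infty((0,\infty)):\ \lim_{s\to0}s^jf^{(j)}(s)=0
\text{ for all }j\ge0\},$$
with the seminorms $\sup_{0<s\le A}|s^jf^{(j)}(s)|$.
\end{enumerate}
The last space contains $\F_\infty$ and all positive powers of $s$. In case
(fB), functions vanishing near $s=0$ are dense in $\F$, as one sees by cutting
off at a small scale.

In all cases $G(\psi):=-f(|\psi|^2)\psi$ is locally Lipschitz. The equation
reads
\begin{equation}\label{NLSG}
i\psi_t+\psi_{xx}=V\psi+G(\psi).
\end{equation}
It is locally well posed in $H^1$ and conserves the mass $\int\rho$ and the
energy
$$H(\psi):=\int\Big(|\psi_x|^2+V\rho-\int_0^\rho f\Big)dx$$
(see \cite{Ca}). Solutions are global and bounded in $H^1$ if the datum is
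small, and for all data if $f(s)\le C(1+s^\sigma)$ with $\sigma<2$.

Let $\X_m$ be the set of solutions on $\R\times\R$ with
$\sup_t\|\psi(t)\|_{H^1}\le m$, with the topology of locally uniform
convergence. We call elements of $\bigcup_m\X_m$ \emph{bounded solutions}. They
are Lipschitz in $t$ with values in $H^{-1}$, hence uniformly H\"older
continuous on $\R^2$ with exponent $1/4$. The Arzel\`a--Ascoli theorem gives

\begin{lemma}\label{lem:compact}
Let $(v_j,f_j)\to(v,f)$ and $W_j\in\W$. Along a subsequence $W_j$ converges
locally uniformly to some $W\in\W$. The sets $\X_m$ of the equations
$(W_j,v_j,f_j)$ lie in one compact subset of $C(\R^2)$, and limits of their
elements along this subsequence belong to the set $\X_m$ of $(W,v,f)$.
\end{lemma}

For $\psi\in\X_m$ and bounded Lipschitz $\theta(x)$ we have
\begin{equation}\label{flux}
\frac{d}{dt}\int\theta\rho=2\int\theta'\im(\bar\psi\psi_x),\qquad
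\rho(t,x)\le2m\Big(\int_x^\infty\rho(t,y)dy\Big)^{1/2}.
\end{equation}
We recognize standing waves by the next lemma, proved in Appendix
\ref{app:rigid}.

\begin{lemma}\label{lem:rigid}
If $\psi$ is a bounded solution and $|\psi(t,x)|$ is independent of $t$ for all
$x\in J$, then $\psi$ is a standing wave.
\end{lemma}

\section{Main Results}
A \emph{stationary measure} is a Borel probability measure on some $\X_m$ which
is invariant under time shifts. Let $\mathcal S\subset H^1$ be the set of
profiles of standing waves. Let $\mathcal A(\psi)$ be the set of weak $H^1$
limit points of $\psi(t)$ as $t\to+\infty$.

\begin{theorem}[Relaxation]\label{main1}
Let $\F$ be as in (fB). There is a residual set of pairs
$(v,f)\in\V\times\F$ such that the following holds for every $W\in\W$.
\begin{enumerate}
\item[(A)] If $\psi$ solves \eqref{NLS} for $t\ge0$ and
$\sup_{t\ge0}\|\psi(t)\|_{H^1}<\infty$, then $\mathcal S\cap\mathcal A(\psi)$
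is not empty and
\begin{equation}\label{relax}
\lim_{T\to\infty}\frac1T\int_0^T\inf_{\phi\in\mathcal S\cap\mathcal A(\psi)}
\|\langle x\rangle^{-1}(\psi(t)-\phi)\|_2\,dt=0 .
\end{equation}
\item[(B)] Every stationary measure is carried by standing waves. Every
solution which is almost periodic in $t$, with values in $H^1$, is a standing
wave.
\end{enumerate}
\end{theorem}

In particular there are no breathers and no KAM tori of dimension greater than
one. Near a trapped soliton the theorem takes the following form.

\begin{corollary}\label{cor:soliton}
Let $(v,f)$ be as in Theorem \ref{main1}, let $W\in\W$, and let
$\{\phi^\omega\}$ be a family of solitons. Put
$\mathcal U:=\{u:\inf_\alpha\|u-e^{i\alpha}\phi^{\omega_0}\|_{H^1}\le r\}$.
Assume that each element of $\mathcal S\cap\mathcal U$ has the form
$e^{i\alpha}\phi^\omega$ and is, up to phase, the only minimizer of $H$ in
$\mathcal U$ at its mass. Then every solution which stays in $\mathcal U$ for
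$t\ge0$ relaxes to the family $\{e^{i\alpha}\phi^\omega\}$ in the sense of
\eqref{relax}. Unless it is a soliton, its forward orbit is not precompact in
$H^1$.
\end{corollary}

\begin{definition}\label{def:confined}
Let $\delta>0$. A bounded solution is $\delta$-confined if, for some $m$,
\begin{equation}\label{confined}
\int_{|x|\ge mL}\rho(t,x)\,dx\le mL^{-\delta}\qquad
\text{for all }L\ge1\text{ and }|t|\le L .
\end{equation}
\end{definition}

Put $M_\alpha(t):=\int|x|^\alpha\rho(t,x)dx$. If
$M_\alpha(t)\le C\langle t\rangle^\beta$ with $0\le\beta<\alpha$, then $\psi$ is
$(\alpha-\beta)$-confined. So a solution which is not $\delta$-confined for any
$\delta>\delta_0$ satisfies
\begin{equation}\label{moments}
\sup_{t\in\R}\,\langle t\rangle^{-\beta}M_\alpha(t)=\infty\qquad
\text{whenever }0\le\beta<\alpha-\delta_0 .
\end{equation}

\begin{theorem}[Delocalization]\label{main2}
Let $\delta_0:=1/2$ in case (fA) and $\delta_0:=0$ in case (fB).
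\begin{enumerate}
\item[(A)] For a residual set of $(v,f)\in\V\times\F$ and every $W\in\W$, the
only bounded solutions which are $\delta$-confined for some $\delta>\delta_0$
are standing waves. All other bounded solutions obey \eqref{moments}.
\item[(B)] Let $v=0$. For a residual set of $f\in\F_\infty$ and every $W\in\W$
the following holds. Let $\psi$ be a bounded solution with $\psi(0)\in H^3$.
Suppose that $\rho(0,\cdot)$ attains its maximum at a single point $x_0$, and
that $\rho_{xx}<0$ and $\im(\bar\psi\psi_{xx})\ne0$ at $(0,x_0)$. Then $\psi$ is
not $\delta$-confined for any $\delta>1/2$.
\end{enumerate}
\end{theorem}

The last theorem involves no genericity.

\begin{theorem}[Pure powers]\label{main3}
Let $v=0$, $W\in\W$ and $f(s)=\pm s^{(p-1)/2}$, where $p>3$ is not an odd
integer. Let $\psi$ be a bounded solution. Suppose that $\psi(0)$ has a simple
zero and is $C^\infty$ near it. Then $\psi$ is not $\delta$-confined for any
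$\delta>\delta_0:=6/(p-1)$, and \eqref{moments} holds.
\end{theorem}

\begin{remark}
Theorem \ref{main3} applies to arbitrarily small nonzero multiples of any
eigenfunction of $-\partial_x^2+W$ other than a ground state. For $p>4$ it
gives power-like growth of the second moment.
\end{remark}

\begin{remark}
By \eqref{flux}, $M_2(t)\le C\langle t\rangle^2$ if $M_2(0)<\infty$. So the
exponent in case (fB) is optimal. The spreading is asserted along a sequence of
times, in at least one time direction (in both, for real data), and it may be
carried by a small part of the mass. In the linear equation such spreading is
avoided by restricting the energy of the datum. Theorem \ref{main2}(A) says
that here no choice of datum avoids it, except a standing wave.
\end{remark}

Theorems \ref{main1} and \ref{main2} are proved in Sections
\ref{sec:prop}--\ref{sec:proof}, and Theorem \ref{main3} in Section
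\ref{sec:power}.

\section{Estimates on the Propagator}\label{sec:prop}
We regard \eqref{NLSG} as an evolution equation in $x$ and decompose in the
time frequency. Let $D:=i\partial_t$. Fix an even
$\vartheta\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and put
$\beta(\tau):=(\vartheta(\tau)-\vartheta(2\tau))1_{\tau>0}$. From now on
$\lambda$ and $\mu$ denote numbers $2^j$, $j\ge0$. Define
$$Q_\lambda:=\vartheta(D/\lambda),\qquad P^\pm_\lambda:=\beta(\pm D/\lambda),
\qquad\text{so that}\quad
1-Q_\lambda=\sum_{\lambda'>\lambda}(P^+_{\lambda'}+P^-_{\lambda'}).$$

Let $i\psi_t+\psi_{xx}=g$ on $\R^2$ with $\psi$ and $g$ bounded. The symbol
$\tau-\xi^2$ does not vanish for $\tau<0$. Inverting it we obtain
\begin{equation}\label{elliptic}
P^-_\lambda\psi=\lambda^{-1}\big[\lambda^{3/2}K^-(\lambda t,\lambda^{1/2}x)\big]*g,
\end{equation}
where $K^-$ is a fixed bounded, rapidly decaying function on $\R^2$.

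For positive frequencies put $\Psi:=(\psi,\lambda^{-1/2}\psi_x)^T$. Since
$|\partial_x^2P^+_\lambda\psi|\le C\lambda$, the function $P_\lambda^+\Psi$ is
continuous and bounded uniformly in $\lambda$. Let $U(\tau;x,y)$ be the transfer
matrix:
$$\partial_xU=\mathbb AU,\qquad U(\tau;y,y)=1,\qquad
\mathbb A:=\begin{pmatrix}0&\lambda^{1/2}\\
\lambda^{-1/2}(W(x)-\tau)&0\end{pmatrix}.$$
Let $K(x,y)$ be the convolution kernel in $t$ of $\beta(D/\lambda)U(D;x,y)$.
Variation of constants gives, with $e_1,e_2$ the standard basis,
\begin{equation}\label{duhamel}
P_\lambda^+\Psi(x)=K(x,y)*\Psi(y)
-\lambda^{-1/2}\int_x^yK(x,y')e_2*(g-W\psi)(y')\,dy' .
\end{equation}

\begin{lemma}\label{lem:kernel}
Let $\nu\ge1$ be an integer. Uniformly in $W\in\W$ and $|x-y|\le\lambda^\nu$,
\begin{gather}
|\beta(\tau/\lambda)U(\tau;x,y)|\le C,\qquad
\|K(x,y)\|_{L^2_t}\le C\lambda^{1/2},\label{K2}\\
\|K(x,y)\|_{L^1_t}\le C\lambda^{1/4}\langle x-y\rangle^{1/2},\qquad
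\|K(x,y)\|_{L^\infty_t}\le C\lambda^{3/4}|x-y|^{-1/2},\label{K1}\\
\int_{|t|\ge\lambda^{-3/8}\langle x-y\rangle}|K(t;x,y)|\,dt
=O(\lambda^{-\infty}).\label{Ktail}
\end{gather}
The same holds with $\beta$ replaced by any function in $C_c^\infty(0,\infty)$.
\end{lemma}

The proof is given in Appendix \ref{app:kernel}. This lemma is the only
information on the linear operator that we use.

\section{Estimates in the Exterior Region}\label{sec:ext}
Fix $\eta>0$ and $f_*\in\F_\infty$, and put
$$\mathcal P:=\V\times\{f\in\F_\infty:\ f=f_*\text{ on }[0,\eta]\}.$$
This is a complete metric space. Let $R\ge2$ be an integer with
$J\subset(-R+1,R-1)$, and let $\gamma=(\gamma_\lambda)$ be a negligible positive
sequence.

\begin{definition}
A bounded solution is $(R,\gamma)$-quiet if
\begin{align}
&\rho(t,x)\le\eta&&\text{for }|t|\le1,\ \big||x|-R\big|\le1,\label{Q1}\\
&|P_\lambda^+\Psi(t,\pm R)|\le\gamma_\lambda&&
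\text{for }|t|\le1\text{ and all }\lambda.\label{Q2}
\end{align}
\end{definition}

\begin{proposition}\label{prop:ext}
There is a countable set $\Gamma$ of pairs $(R,\gamma)$ with the following
properties, for all $(v,f)\in\mathcal P$ and $W\in\W$.
\begin{enumerate}
\item[(A)] If $\delta>1/2$, every $\delta$-confined solution is quiet for some
pair in $\Gamma$.
\item[(B)] If $f_*=0$ on $[0,\eta]$, the same is true for every $\delta>0$. In
this case, for every stationary measure, almost every solution is quiet for
some pair in $\Gamma$.
\end{enumerate}
\end{proposition}

It is essential that $\Gamma$ does not depend on $(v,f)\in\mathcal P$.

\begin{proof}
We may take $\delta$ rational and $m$ an integer. Let $A$ be an integer which
bounds $|v|$ and $\sup_{[0,m^2]}|f|$. The constants below depend only on
$m,\delta,A,R$, on $\W$, on bounds for derivatives of $f_*$, and on the power of
$\lambda$ being estimated. This gives countability. We treat $x=R$; the case
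$x=-R$ is symmetric. For $0\le a\le1$ put
$$\Omega_a:=\{(t,x):\ x\ge R-a,\ |t|\le(1+a)x/R\}.$$
On $\Omega_1$ we have $V=W$. If $a'<a$ and $(t,x)\in\Omega_{a'}$, then $\Omega_a$
contains a disc of fixed radius around $(t,x)$. For large $\lambda$ it also
contains the sector
\begin{equation}\label{sector}
\{(t',y):\ y\ge x,\ |t'-t|\le\lambda^{-3/8}\langle y-x\rangle\}.
\end{equation}

Let $L:=\lambda^\nu/2$. Average \eqref{duhamel} over $y\in[x+L,x+2L]$ with a
smooth weight, and remove $\psi_y$ by integrating by parts. Since
$\partial_yKe_2=-\lambda^{1/2}Ke_1$, we obtain for $x\ge R-1$
\begin{equation}\label{star}
\begin{split}
|P_\lambda^+\Psi(t,x)|&\le\frac CL\int_{x+L}^{x+2L}|K(x,y)*\psi(y)|(t)\,dy\\
&\quad+\lambda^{-1/2}\int_x^{x+2L}|K(x,y)*G(\psi(y))|(t)\,dy=:I_1+I_2 .
\end{split}
\end{equation}
By \eqref{Ktail}, the integrations can be restricted to the sector
\eqref{sector} with a negligible error.

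\emph{Confined solutions.} Let $\psi\in\X_m$ satisfy \eqref{confined} and let
$R\ge2m$. By \eqref{confined} and \eqref{flux},
\begin{equation}\label{tail}
\int_x^\infty\rho(t,y)dy\le Cx^{-\delta},\qquad
\rho(t,x)\le Cx^{-\delta/2}\qquad\text{on }\Omega_1,
\end{equation}
with $C=C(m,\delta)$. We fix $R$ so large that $\rho\le\eta$ on $\Omega_1$. This
gives \eqref{Q1}. The Schwarz inequality, \eqref{K2} and \eqref{tail} give
\begin{equation}\label{I1}
I_1\le C\lambda^{1/2}L^{-\delta/2}+O(\lambda^{-\infty})\qquad\text{on }\Omega_1 .
\end{equation}
This is smaller than any given power of $\lambda$ if $\nu$ is large. If $f_*=0$
on $[0,\eta]$, then $G(\psi)=0$ on $\Omega_1$. Hence $I_2$ is negligible on
$\Omega_0$, and \eqref{Q2} follows.

Now let $f_*$ be arbitrary and $\delta>1/2$. On $\Omega_1$ we have
$G(\psi)=G_*(\psi):=-f_*(\rho)\psi$. We show that, for $s\ge0$ and $a'<a<1$,
\begin{equation}\label{boot}
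\begin{split}
&\text{if }\ |\psi-Q_\mu\psi|\le C\mu^{-s}\text{ on }\Omega_a\text{ for all }\mu,\\
&\text{then }\ |P_\lambda^+\Psi|+|P^-_\lambda\psi|\le C\lambda^{-s-1/16}
\text{ on }\Omega_{a'}\text{ for all }\lambda .
\end{split}
\end{equation}
Take $\mu\approx\lambda^{1-\theta}$ with $\theta=1/(16s+16)$, and put
$u:=Q_\mu\psi$. The $j$-th time derivatives of $Wu$ and $G_*(u)$ are $O(\mu^j)$.
So these functions contribute negligibly at frequencies $\pm\lambda$. On
$\Omega_a$,
$$|G_*(\psi)-G_*(u)|\le C(\rho+|u|^2)\mu^{-s}.$$
By \eqref{elliptic}, $|P_\lambda^-\psi|\le C\lambda^{-1}\mu^{-s}$ on
$\Omega_{a'}$.

To estimate $I_2$, note that on $\Omega_a$ the function $|u|^2$ obeys the first
bound in \eqref{tail}, up to a negligible error. By the $L^1$ bound in
\eqref{K1}, the range $y-x\le1$ contributes $C\lambda^{-1/4}\mu^{-s}$. By the
$L^\infty$ bound, a dyadic range $\ell\le y-x\le2\ell$, $\ell\ge1$, contributes at
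most
$$C\lambda^{-1/2}\cdot\lambda^{3/4}\ell^{-1/2}\cdot\lambda^{-3/8}\ell\cdot
\ell^{-\delta}\cdot\mu^{-s}=C\lambda^{-1/8}\ell^{1/2-\delta}\mu^{-s}.$$
These terms are summable, and
$\lambda^{-1/8}\mu^{-s}\le C\lambda^{-s-1/16}$. With \eqref{I1} this proves
\eqref{boot}. Summing over $\lambda$ recovers the hypothesis of \eqref{boot} on
$\Omega_{a'}$ with $s+1/16$. Starting from $s=0$ we reach any power in finitely
many steps, and \eqref{Q2} follows.

\emph{Stationary measures.} Let $f_*=0$ on $[0,\eta]$. For $\psi\in\X_m$ and
$(t,x)\in\Omega_1$, use \eqref{flux} with $\theta$ rising linearly from $0$ to
$1$ on $[x/2,x]$:
$$\int_x^\infty\rho(t,y)dy\le\int_{x/2}^\infty\rho(0,y)dy+8m^2/R .$$
Hence each $\psi\in\X_m$ belongs, for some $R$, to the set $\mathcal E_R$ of
solutions with $\rho\le\eta$ on $\Omega_1$ and on its mirror image. For
$\psi\in\mathcal E_R$ the term $I_2$ is negligible on $\Omega_0$.

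For fixed $y$, $\psi(t,y)$ is a stationary process. By its spectral
representation and \eqref{K2}, for $j=0,1$,
$$\mathbb E\,|\partial_t^jK(R,y)*\psi(y)|^2(t)\le
C\lambda^{2j}\,\mathbb E\rho(0,y).$$
Use the Sobolev inequality in $t$ and $\int\mathbb E\rho(0,y)dy\le m^2$. We
obtain $\mathbb E\sup_{|t|\le1}I_1(t,R)\le C\lambda L^{-1/2}$. Since $\nu$ is
arbitrary, $S_\lambda:=\sup_{|t|\le1}|P_\lambda^+\Psi(t,R)|$ satisfies
$\mathbb E[1_{\mathcal E_R}S_\lambda]\le\gamma'_\lambda$, where the negligible
positive sequence $\gamma'$ is determined by $m,A,R$. The sum
$\sum_\lambda S_\lambda/(\lambda\gamma_\lambda')$ is therefore finite almost
everywhere on $\mathcal E_R$. So \eqref{Q2} holds with
$\gamma_\lambda=j\lambda\gamma'_\lambda$ for some integer $j=j(\psi)$.
\end{proof}

\section{Smoothness of Quiet Solutions}
Let $[x_1,x_2]\subset[-R,R]$ contain $R$ or $-R$; it may be a single point. Put
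$B_a:=[-a,a]\times[x_1-a,x_2+a]$.

\begin{lemma}\label{lem:smooth}
Let $G$ be smooth and $0<a'<a\le1$. Let $\psi$ be uniformly continuous on
$\R^2$, satisfy \eqref{Q2}, and solve
$$i\psi_t+\psi_{xx}=V(x)\psi+G(\psi)+e .$$
Assume $|\psi|,|V|,|e|\le A$ on $\R^2$ and $|e|\le\eps$ on $B_a$. Then, for
every $N$,
\begin{enumerate}
\item[(A)] $|\psi-Q_\lambda\psi|\le C(\lambda^{-N}+\lambda^{-1/4}\eps)$ on
$B_{a'}$;
\item[(B)] if $V$ has bounded derivatives, there is $\varphi$ with
$\|\varphi\|_{C^N(\R^2)}\le C$ and $|\psi-\varphi|\le C\eps$ on $B_{a'}$.
\end{enumerate}
Here $C$ depends only on $N,a,a',A,R,\gamma$ and on bounds for finitely many
derivatives of $G$ and, in (B), of $V$. Their number depends only on $N$.
\end{lemma}

\begin{proof}
Let $\Pi_\lambda:=Q_\lambda$ in case (A), and
$\Pi_\lambda:=Q_\lambda\vartheta(i\partial_x/\lambda)$ in case (B). Suppose that
\begin{equation}\label{hyp}
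|\psi-\Pi_\mu\psi|\le C(\mu^{-s}+\eps)\quad\text{on }B_a\text{ for all }\mu .
\end{equation}
This is true for $s=0$. Take $\mu\approx\lambda^{1-\theta}$ with
$\theta=1/(8s+8)$. Let $g$ be the right hand side of the equation and
$g_\mu:=V\Pi_\mu\psi+G(\Pi_\mu\psi)$. Then $|g-g_\mu|\le C(\mu^{-s}+\eps)$ on
$B_a$, and $g_\mu$ contributes negligibly at frequencies $\pm\lambda$.

Apply \eqref{elliptic}, and apply \eqref{duhamel} with $W=0$ and $y=\pm R$. The
boundary term is negligible on $B_{a'}$, by \eqref{Q2} and Lemma
\ref{lem:kernel} for a cutoff equal to $1$ on $\operatorname{supp}\beta$. By
\eqref{K1} and \eqref{Ktail} we find on $B_{a'}$
$$|P_\lambda^\pm\psi|\le C\lambda^{-1/4}(\mu^{-s}+\eps)
\le C(\lambda^{-s-1/8}+\lambda^{-1/4}\eps).$$
Summation gives the same bound for $\psi-Q_\lambda\psi$. In case (B) we also
write
$$(Q_\lambda-\Pi_\lambda)\psi=(1-\vartheta(i\partial_x/\lambda))\partial_x^{-2}
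Q_\lambda(g-D\psi).$$
On the right we may subtract $g_\mu$ from $g$ and $\Pi_\mu\psi$ from $\psi$, with
a negligible error. So this term is $O(\lambda^{-1}(\mu^{-s}+\eps))$ on
$B_{a'}$.

Thus \eqref{hyp} holds on any smaller box with $s+1/8$. After finitely many
steps through intermediate boxes,
$|\psi-\Pi_\lambda\psi|\le C(\lambda^{-N-1}+\lambda^{-1/4}\eps)$ on a box
slightly larger than $B_{a'}$. This proves (A).

For (B) we may assume $\eps\le1$. Let $\lambda$ be the largest dyadic number
with $\lambda^{-N-1}\ge\eps$, or $\lambda=\infty$ if $\eps=0$. For $\mu<\lambda$
the function $(\Pi_{2\mu}-\Pi_\mu)\psi$ is $O(\mu^{-N-1})$ on the box. It is
reproduced by $\Pi_{4\mu}$, so its derivatives of order $j\le N$ are
$O(\mu^{j-N-1})$ near $B_{a'}$. Hence $\Pi_\lambda\psi$ is bounded in $C^N$ near
$B_{a'}$. We let $\varphi$ be its product with a fixed cutoff.
\end{proof}

From now on $[x_1,x_2]=[-R,R]$, unless stated otherwise. Taking $\eps=0$ we see
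that quiet solutions are smooth on $B_{3/4}$.

\section{Emission of Radiation}\label{sec:emit}
The following proposition takes the place of the Fermi Golden Rule.

\begin{proposition}\label{prop:local}
Fix $m,R,\gamma$. For a residual set of $(v,f)\in\mathcal P$ and all $W\in\W$,
every $(R,\gamma)$-quiet $\psi\in\X_m$ satisfies $\rho_t=0$ at each point of
$(-\frac12,\frac12)\times J$ where $\rho>\eta$.
\end{proposition}

Let $x_0$ be a rational interior point of $J$, let $s_0>\eta$ be rational, and
let $l\ge1$ be an integer. Let $\mathcal B=\mathcal B(x_0,s_0,l)$ be the set of
$(v,f)\in\mathcal P$ for which there exist $W\in\W$, an $(R,\gamma)$-quiet
$\psi\in\X_m$ and $|t_0|\le\frac12$ with
\begin{equation}\label{cross}
\begin{gathered}
\rho(t_0,x_0)=s_0,\qquad|\rho_t(t_0,x_0)|\ge1/l,\\
|\rho(t_0,x)-s_0|+|\rho_x(t_0,x)|\ge1/l\quad\text{for }|x|\le R .
\end{gathered}
\end{equation}

We now define the two ripples. Fix a real $b_*\in C_c^\infty(-1,1)$, $b_*\ne0$.
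For large integers $k$ and $n$ put
$$\kappa:=n^{-k},\qquad\eps:=\kappa^2,\qquad d:=2k+4,\qquad b:=b_*^{(d)},$$
\begin{equation}\label{ripples}
q(x):=\kappa\,b(n(x-x_0)),\qquad h(s):=\eps\,b(n(s-s_0)).
\end{equation}
As $n\to\infty$, $q''$ and $h$ tend to $0$ in $C^{k-3}$.

\begin{lemma}\label{lem:emit}
Let $(v,f)\in\mathcal P$ and let $k\ge7$ be sufficiently large. Then
$(v+q'',f+h)\in\mathcal P\setminus\mathcal B$ for all large $n$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Along a convergent sequence in $\mathcal B$ the corresponding solutions are
bounded in $C^2(B_{3/4})$, by Lemma \ref{lem:smooth}(B). Therefore
\eqref{cross}, as well as \eqref{Q1} and \eqref{Q2}, passes to the limit in
Lemma \ref{lem:compact}. So $\mathcal B$ is closed. It has empty interior by
Lemma \ref{lem:emit}, since $k$ is arbitrarily large.

For a rational interval $I\subset J$, the set of $v$ with $|v^{(j)}|\le w_j$ on
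$I$ for all $j\ge3$ is also closed and nowhere dense. Take $(v,f)$ outside all
these countably many sets. Then, for every $W\in\W$, $V'''$ does not vanish
identically on any subinterval of $J$.

Suppose that a quiet solution has $\rho>\eta$ and $\rho_t\neq0$ on an open
rectangle in $(-\frac12,\frac12)\times J$. There we write
$\psi=\sqrt\rho\,e^{iS}$. If $\rho_x\equiv0$ on the rectangle, the equation gives
$S_{xx}=-\rho_t/(2\rho)$ and $V=f(\rho)-S_t-S_x^2$. Then $S$ and $V$ are
quadratic in $x$, which is excluded. So $\rho_x\neq0$ on a smaller rectangle.

By Sard's theorem the latter contains a point $(t_0,x_0)$ such that
$s_0:=\rho(t_0,x_0)$ is a regular value of $\rho(t_0,\cdot)$ on $[-R,R]$. This is
an open condition on $(t_0,x_0)$. Since $\rho_t\ne0$, we can make $x_0$ and then
$s_0$ rational. Then \eqref{cross} holds for some $l$, a contradiction.
\end{proof}

\subsection{Proof of Lemma \ref{lem:emit}}\label{sub:emit}
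For large $n$ the perturbed pair lies in $\mathcal P$. Suppose it lies in
$\mathcal B$ for a sequence $n\to\infty$. We obtain $W$, $t_0$ and quiet
solutions $\psi$, all depending on $n$, which satisfy \eqref{cross} and
\begin{equation}\label{pert}
\mathcal N(\psi):=i\psi_t+\psi_{xx}-(V+q'')\psi-G(\psi)=-h(\rho)\psi .
\end{equation}
Here $V=W+v$, and $G$ corresponds to the unperturbed $f$. All constants below
are independent of $n$. We take $k$ so large that Lemma \ref{lem:smooth}(B),
applied with the perturbed coefficients and $e=0$, bounds $\psi$ in
$C^3(B_{3/4})$.

We denote the linearization at a function $\varphi$ by
$$L_\varphi w:=iw_t+w_{xx}-Vw-G'(\varphi)w=\mathcal Dw-E\bar w,$$
where $\mathcal D:=i\partial_t+\partial_x^2-V+f+|\varphi|^2f'$ and
$E:=-f'\varphi^2$, with $f,f'$ evaluated at $|\varphi|^2$. This real-linear
operator is symmetric for $\langle w,z\rangle:=\re\iint w\bar z\,dx\,dt$.

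For $j\le d$ let $q_j(x):=\kappa n^{-j}b_*^{(d-j)}(n(x-x_0))$. Then $q_0=q$,
$q_j'=q_{j-1}$, and
\begin{equation}\label{comm}
L_\varphi(q_jc)=q_{j-2}c+2q_{j-1}c_x+q_jL_\varphi c .
\end{equation}
We write $1_n$ for the indicator function of $\{|x-x_0|\le1/n\}$.

\subsubsection{The first step: expansion of $\psi$}
Let $N$ be large compared with $k$. Regard $e=q''\psi-h(\rho)\psi=O(\kappa n^2)$
as an error. Lemma \ref{lem:smooth}(B) gives $\varphi_1$, bounded in $C^N$, with
$\psi=\varphi_1+O(\kappa n^2)$ on $B_{7/8}$. Define
$$\psi_1:=\sum_{j=0}^dq_jc_j,\qquad c_0:=\varphi_1,\quad c_1:=-2\partial_xc_0,
\quad c_{j+2}:=-2\partial_xc_{j+1}-L_{\varphi_1}c_j .$$
By \eqref{comm}, $L_{\varphi_1}\psi_1=q''\varphi_1+O(\kappa n^{1-d})$. The
function $\psi-\psi_1$ still satisfies \eqref{Q2}. It solves the unperturbed
equation with the error
\begin{align*}
e={}&q''(\psi-\varphi_1)-h(\rho)\psi-\big(L_{\varphi_1}\psi_1-q''\varphi_1\big)\\
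&+G(\psi)-G(\psi-\psi_1)-G'(\varphi_1)\psi_1 .
\end{align*}
This is bounded on $\R^2$ and is $O(\kappa^2n^4)$ on $B_{7/8}$. A second
application of Lemma \ref{lem:smooth}(B) gives $\varphi$, bounded in $C^N$, such
that
\begin{equation}\label{expansion}
\psi=\varphi+q\varphi+O(\kappa n^{-1})1_n+O(\kappa^2n^4)\qquad\text{on }B_{3/4}.
\end{equation}

Put $\tilde\rho:=|\varphi|^2$. By interpolation $\psi-\varphi\to0$ in
$C^1(B_{3/4})$. By \eqref{cross} and \eqref{Q1} there is $t_1\in(0,\frac14)$,
independent of $n$, such that for $|t-t_0|\le t_1$ and $|x|\le R+\frac12$
\begin{equation}\label{regular}
|\tilde\rho-s_0|\le1/n\quad\Longrightarrow\quad|x|<R\ \text{ and }\
|\tilde\rho_x|\ge1/(2l).
\end{equation}
Along a subsequence, the values of $\varphi,\tilde\rho_t,\tilde\rho_x$ at
$(t_0,x_0)$ converge to nonzero numbers $\varphi_*,a_*,c_*$. Also
$\tilde\rho(t_0,x_0)=s_0+O(\kappa)$.

We need one more decomposition. Take $\lambda\approx n^{1/2}$ and put
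$u:=Q_\lambda\psi$, $w:=\psi-u$. Apply Lemma \ref{lem:smooth}(A) with the bounded
potential $V+q''$ and $e=-h(\rho)\psi$. Apply it also with $x_1=x_2=\pm R$, where
$e=0$ by \eqref{Q1}. This gives
\begin{equation}\label{wbound}
|w|\le Cn^{-1/8}\eps\ \text{ on }B_{3/4},\qquad
w=O(n^{-\infty})\ \text{ on }B_{3/4}\cap\{|x|\ge R\}.
\end{equation}

\subsubsection{The second step: a wave of frequency $n$}
Let $\sigma\in C_c^\infty(1,2)$ be a complex function, to be chosen later. Put
$T:=n(t-t_0)$, $X:=n^{1/2}(x-x_0)$ and
$$z_j(t,x):=n^{-j/2}Z_j(T,X),\qquad
Z_j(T,X):=\int e^{i(\sqrt\tau X-\tau T)}\tau^{-j/2}\sigma(\tau)\,d\tau .$$
Then $\partial_xz_j=iz_{j-1}$ and $i\partial_tz_j=z_{j-2}$. The $Z_j$ are
bounded. By non-stationary phase,
\begin{equation}\label{Zdecay}
|Z_j(T,X)|\le C\langle T\rangle^{-3}\quad\text{on each region }
X^2\le C'\langle T\rangle .
\end{equation}

Take $\chi\in C_c^\infty(-t_1,t_1)$ with $\chi(0)=1$. Put $a_0:=\chi(t-t_0)$ and
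$b_0:=b_1:=0$, and define recursively
\begin{align*}
2i\partial_xa_{j+1}&=-\mathcal Da_j+E\bar b_j,\qquad a_{j+1}(t,x_0)=0,\\
2b_{j+2}&=-2i\partial_xb_{j+1}+\mathcal Db_j-E\bar a_j .
\end{align*}
These functions are supported in $|t-t_0|<t_1$. On $B_{3/4}$ they have as many
bounded derivatives as we need, since $N$ is large. Set
$$z:=\sum_{j=0}^{d+1}(a_jz_j+b_j\bar z_j).$$
A direct computation gives
\begin{align*}
L_\varphi(a_jz_j+b_j\bar z_j)={}&2i(\partial_xa_j)z_{j-1}
+(\mathcal Da_j-E\bar b_j)z_j\\
&-2b_j\bar z_{j-2}-2i(\partial_xb_j)\bar z_{j-1}
+(\mathcal Db_j-E\bar a_j)\bar z_j .
\end{align*}
The sum telescopes, and $L_\varphi z=O(n^{-d/2})=O(\kappa n^{-2})$.

To account for the ripple in the potential, put $\tilde z:=z+qz-2q_1z_x$. By
\eqref{comm},
$$(L_\varphi-q'')\tilde z=(1+q)L_\varphi z-4qz_{xx}-2q_1L_\varphi(z_x)
-q''(\tilde z-z).$$
Let $\Theta:=1_n\langle T\rangle^{-3}$, so that $\iint\Theta\le Cn^{-2}$. By
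\eqref{Zdecay},
\begin{equation}\label{zbounds}
1_n|z|\le C\Theta,\qquad|\tilde z-z|\le C\kappa\Theta,\qquad
|(L_\varphi-q'')\tilde z|\le C\kappa(n\Theta+n^{-2}).
\end{equation}
Finally put $Z:=\zeta(x)\tilde z$, where $\zeta$ is a fixed cutoff equal to $1$
on $[-R,R]$ and supported in $|x|<R+\frac12$.

\subsubsection{The third step: the amplitude of the emitted wave}
We compute $\mathcal I:=\langle h(\rho)\psi,Z\rangle$ in two ways. By
\eqref{pert},
$$-h(\rho)\psi=\mathcal N(u)+(L_\varphi-q'')w
+O\big((|\psi-\varphi|+|w|)|w|\big).$$

Applying $Q_\lambda$ to \eqref{pert} we find
$\mathcal N(u)=Q_\lambda[G(\psi)-h(\rho)\psi]-G(u)$. So the $r$-th time
derivative of $\mathcal N(u)$ is $O(n^{r/2})$. The function $Z$ is a
combination of $z_j$ and $\bar z_j$, $j\ge-1$, whose coefficients have bounded
time derivatives. Write $z_j=(i\partial_t)^rz_{j+2r}$ with $r=6k+5$ and
integrate by parts. This gives
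$\langle\mathcal N(u),Z\rangle=O(n^{(1-r)/2})=O(\eps\kappa n^{-2})$.

In the second term we move the operator onto $Z$. By \eqref{wbound} the terms
with derivatives of $\zeta$ are negligible. By \eqref{wbound} and
\eqref{zbounds} the rest is $O(\eps\kappa n^{-9/8})$. By \eqref{expansion} the
third term contributes $O(\eps\kappa n^{-2}+\eps\kappa^2n^4)$. Therefore
\begin{equation}\label{upper}
\mathcal I=o(\eps\kappa/n).
\end{equation}

On the other hand, the first two derivatives of the map
$\psi\mapsto h(|\psi|^2)\psi$ are $O(\eps n)$ and $O(\eps n^2)$. So
\eqref{expansion} gives
\begin{equation}\label{source}
h(\rho)\psi=h(\tilde\rho)\varphi+2h'(\tilde\rho)\tilde\rho\,q\varphi
+O(\eps\kappa)1_n+O(\eps\kappa^2n^5).
\end{equation}
Since $k\ge7$, the two error terms contribute $O(\eps\kappa n^{-2})$ to
$\mathcal I$. Replacing $Z$ by $\zeta z$ in the other two terms causes an error
of the same size.

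The first term in \eqref{source} is the largest, but it does not radiate.
Indeed, by \eqref{regular} we may write
$$h(\tilde\rho)=\eps\,(n^{-1}\tilde\rho_x^{-1}\partial_x)^d\,
b_*(n(\tilde\rho-s_0))$$
and integrate by parts $d$ times. Each $x$-derivative of $z$ costs $n^{1/2}$. So
this term contributes $O(\eps n^{-d/2})=O(\eps\kappa n^{-2})$.

In the second term we use the variables $T$ and $Y:=n(x-x_0)$. For fixed $T,Y$
we have $n(\tilde\rho-s_0)\to a_*T+c_*Y$ and $z\to Z_0(T,0)$. By \eqref{zbounds}
and dominated convergence,
\begin{equation}\label{lower}
\frac{n\,\mathcal I}{\eps\kappa}\longrightarrow
2s_0\re\Big(\bar\varphi_*\int\Phi(T)Z_0(T,0)\,dT\Big)
=2s_0\re\Big(\bar\varphi_*\int\hat\Phi(\tau)\sigma(\tau)\,d\tau\Big),
\end{equation}
where $\Phi(T):=\int b'(a_*T+c_*Y)b(Y)\,dY$ and
$\hat\Phi(\tau):=\int e^{-i\tau T}\Phi(T)dT$.

Since $a_*c_*\ne0$, $\Phi$ is a convolution of two nonzero compactly supported
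functions. Thus $\hat\Phi$ is a nonzero entire function. It does not depend on
$\sigma$, and we choose $\sigma$ so that the limit in \eqref{lower} is not zero.
This contradicts \eqref{upper}.\hfill$\square$

\section{Proof of the Main Theorems \ref{main1} and \ref{main2}}\label{sec:proof}
\subsection{Proof of Theorems \ref{main1}(B) and \ref{main2}(A)}
Define the continuous function
$$\osc(\psi):=\max\{|\rho(t,x)-\rho(0,x)|:\ |t|\le1,\ x\in J\}.$$
By Lemma \ref{lem:rigid}, a bounded solution is a standing wave if and only if
$\osc$ vanishes on all its integer time shifts. For integer $m$ and rational
$\delta>\delta_0$ we define two subsets of $\V\times\F$.
\begin{itemize}
\item $\mathcal C_{m,\delta}$ consists of the pairs for which, with some
$W\in\W$, there is $\psi\in\X_m$ satisfying \eqref{confined} and
$\osc(\psi)\ge1/m$.
\item In case (fB), $\mathcal C_m$ consists of the pairs for which, with some
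$W\in\W$, there is a stationary measure $\mathbb P$ on $\X_m$ with
$\mathbb P(\osc\ge1/m)\ge1/m$.
\end{itemize}
The first set is closed by Lemma \ref{lem:compact} and Fatou's lemma. The
second is closed as well. Indeed, by Lemma \ref{lem:compact} the measures have
a weak limit point. It is a stationary measure of the limiting equation, and
the measure of a closed set cannot drop in the limit.

We claim that these sets have empty interior. Let $\mathcal O\subset\V\times\F$
be open and nonempty. Choose $(v_*,f_*)\in\mathcal O$ and $0<\eta<1/m$. In case
(fB) choose them so that $f_*=0$ on $[0,\eta]$. The space $\mathcal P$ of Section
\ref{sec:ext} is continuously embedded in $\V\times\F$, so
$\mathcal O\cap\mathcal P$ is open in $\mathcal P$ and nonempty. By Baire's
theorem it contains a pair $(v,f)$ for which Proposition \ref{prop:local} holds
with every $(R,\gamma)\in\Gamma$.

Fix this pair and any $W\in\W$. If all rational time shifts of $\psi\in\X_m$ are
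quiet for pairs in $\Gamma$, then $\max(\rho,\eta)$ is independent of $t$ on
$J$. Hence $\osc(\psi)\le\eta<1/m$. Time shifts preserve $\delta$-confinement,
with a different constant, and they preserve stationary measures. By
Proposition \ref{prop:ext}, the bound $\osc(\psi)<1/m$ therefore holds for every
$\delta$-confined $\psi\in\X_m$. In case (fB) it also holds almost everywhere
for each stationary measure on $\X_m$. So $(v,f)$ lies in neither set, and the
claim is proved.

Now let $(v,f)$ lie outside all $\mathcal C_{m,\delta}$ and $\mathcal C_m$. Then
$\osc$ vanishes on all time shifts of a confined solution, which gives Theorem
\ref{main2}(A). It also vanishes almost everywhere for each stationary measure,
which gives the first assertion of Theorem \ref{main1}(B). The hull of an almost
periodic solution carries a stationary measure of full support, its Haar
measure. Standing waves form a closed subset of $\X_m$, so the second assertion
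follows.\hfill$\square$

\subsection{Proof of Theorem \ref{main1}(A) and Corollary \ref{cor:soliton}}
We use the Krylov--Bogolyubov construction. Extend $\psi$ by $\psi(t):=\psi(0)$
for $t<0$. Its time shifts lie in a compact subset of $C(\R^2)$. Put
$\mathbb P_T:=T^{-1}\int_0^T\delta_{\psi(\cdot+s)}\,ds$.

Any weak limit point $\mathbb P$ of $\mathbb P_T$, $T\to\infty$, is invariant
under shifts. It is carried by limits of $\psi(\cdot+s_j)$ with $s_j\to\infty$.
These belong to some $\X_m$ and take values in $\mathcal A(\psi)$. By Theorem
\ref{main1}(B), $u(0)\in\mathcal S\cap\mathcal A(\psi)$ for $\mathbb P$-almost
every $u$. The function
$$u\mapsto\inf_{\phi\in\mathcal S\cap\mathcal A(\psi)}
\|\langle x\rangle^{-1}(u(0)-\phi)\|_2$$
is continuous on our compact set and vanishes $\mathbb P$-almost everywhere.
This holds for each limit point $\mathbb P$, and \eqref{relax} follows.

In Corollary \ref{cor:soliton} the set $\mathcal U$ is weakly closed. So
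$\mathcal A(\psi)\subset\mathcal U$, which gives the first statement. If the
orbit is precompact, an element of $\mathcal S\cap\mathcal A(\psi)$ is a strong
limit point and has the mass and energy of $\psi(0)$. By uniqueness of the
minimizer, $\psi(0)$ is then a soliton.\hfill$\square$

\subsection{Proof of Theorem \ref{main2}(B)}
At a maximum of $\rho$ the ripple $h$ radiates by itself. Let $m$ be an
integer, and let $s_0>0$ and $\delta>1/2$ be rational. Let $\mathcal C'$ be the
set of $f\in\F_\infty$ for which, with $v=0$, there are $W\in\W$, $|x_0|\le m$
and $\psi\in\X_m$ satisfying \eqref{confined} and
\begin{equation}\label{peak}
\begin{gathered}
\rho(0,x_0)=s_0,\qquad|\rho_t(0,x_0)|\ge1/m,\\
\rho(0,x)\le s_0-\tfrac1m\min(1,|x-x_0|^2)\quad\text{for all }x .
\end{gathered}
\end{equation}

Suppose that a solution as in the theorem is $\delta$-confined. It is smooth by
Proposition \ref{prop:ext}(A) and Lemma \ref{lem:smooth}. For small $t$ the
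maximum of $\rho(t,\cdot)$ remains unique and non-degenerate. Its height has
derivative $-2\im(\bar\psi\psi_{xx})(0,x_0)\ne0$ at $t=0$, so it takes rational
values. A time shift of $\psi$ thus satisfies \eqref{peak} for some $m$ and
$s_0$. It suffices to show that each $\mathcal C'$ is nowhere dense.

Put $\eta:=s_0/2$. By the proof of Proposition \ref{prop:ext}, the solutions in
question are $(R,\gamma)$-quiet, where $R>m$ depends only on $m,\delta,s_0$. The
sequence $\gamma$ can be taken the same along a convergent sequence of
nonlinearities. Lemmas \ref{lem:smooth} and \ref{lem:compact} then show that
$\mathcal C'$ is closed.

Suppose that $f+h\in\mathcal C'$ for a sequence $n\to\infty$, with $h$ as in
\eqref{ripples} and $k$ large. Since $h=0$ on $[0,\eta]$, $\gamma$ is independent
of $n$. Repeat Subsection \ref{sub:emit} with $t_0=0$ and $t_1=\frac18$, and with
all $q_j$ replaced by $0$. The proof of \eqref{upper} did not use
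\eqref{regular}. Hence $\mathcal I=o(\eps\kappa/n)$.

On the support of $h(\rho)$, \eqref{peak} and the bound on $\rho_t$ give
$X^2\le C\langle T\rangle$ for $|x|\le R+\frac12$. So \eqref{Zdecay} applies
there. Since $\psi$ is bounded in $C^3$, along a subsequence
$\psi(0,x_0)\to\psi_*\ne0$ and $n(\rho-s_0)\to a_*T-c_*X^2$, with $a_*\ne0$ and
$c_*>0$. By dominated convergence,
\begin{align*}
\frac{n^{3/2}\,\mathcal I}{\eps}\longrightarrow{}&
\re\Big(\bar\psi_*\iint b(a_*T-c_*X^2)Z_0(T,X)\,dT\,dX\Big)\\
={}&\re\Big(\frac{\bar\psi_*}{|a_*|}\int\sigma(\tau)\,\hat b(\tau/a_*)
\int e^{i(\sqrt\tau X-\tau c_*X^2/a_*)}dX\,d\tau\Big).
\end{align*}
The Fresnel integral converges uniformly for $\tau\in[1,2]$ and never vanishes.
The function $\hat b$ is entire and nonzero. So the limit is nonzero for a
suitable $\sigma$, a contradiction. Thus $\mathcal C'$ has empty
interior.\hfill$\square$

\section{Proof of Theorem \ref{main3}}\label{sec:power}
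Now $G(\psi)=\mp|\psi|^{p-1}\psi$, and the singularity of $G$ at $0$ replaces the
ripples. Suppose that $\psi\in\X_m$ satisfies \eqref{confined} with
$\delta>6/(p-1)$. The set $\W$ is translation invariant, so we may move the zero
of $\psi(0)$ to $x=R:=4m$. Then \eqref{tail} holds on $\Omega_1$ with some
constant, and so do \eqref{star} and \eqref{I1}.

\subsection{Regularity in time}
Suppose that $|P_\lambda^\pm\psi|\le C\lambda^{-s}$ on $\Omega_a$, where
$0<s<p$ and $s$ is not an integer. This is true for $s=1/4$. Then the functions
$\psi(\cdot,x)$ are uniformly bounded in $C^s$ on the slices of a slightly
smaller region.

We use the standard composition estimate (see \cite[Appendix A]{Ho}): if $G$ is
Lipschitz and $C^s$ on the unit disc and $|u|\le1$, then
$\|G(u)\|_{C^s}\le C(1+\|u\|_{C^s})$, uniformly on intervals of length at least
one. By homogeneity it gives
$\|G(u)\|_{C^s}\le C\|u\|_\infty^{p-1}\|u\|_{C^s}$. So, by \eqref{tail}, the
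part of $G(\psi)$ at frequencies of size $\lambda$ is bounded on a smaller
region by
$$C\lambda^{-s}x^{-\delta(p-1)/4}+O(\lambda^{-\infty}).$$

Since $\delta(p-1)/4>3/2$, the $L^1$ bound in \eqref{K1} gives
$I_2\le C\lambda^{-s-1/4}$. Together with \eqref{I1} and \eqref{elliptic} this
yields $|P_\lambda^\pm\psi|\le C\lambda^{-s-1/4}$ on $\Omega_{a'}$ for any
$a'<a$. After finitely many steps the exponent exceeds $p$. Therefore
\begin{equation}\label{timereg}
\partial_t^j\psi\ \text{ is continuous near }(0,R)\ \text{ for all integers }
j\le p .
\end{equation}

\subsection{Expansion at the zero}
Put $y:=x-R$ and $u_j(y):=\partial_t^j\psi(0,x)$. Differentiating the equation we
obtain, for $j+1\le p$,
\begin{equation}\label{jets}
iu_{j+1}=-u_j''+Wu_j+\partial_t^jG(\psi)\big|_{t=0}.
\end{equation}
Let $\Sigma^a$ be the class of functions $r$, smooth for small $y\ne0$, with
$|r^{(l)}(y)|\le C_l|y|^{a-l}$ for all $l$. The function $u_0$ is $y$ times a
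smooth nonvanishing function. Hence $G^{(l)}(u_0)\in\Sigma^{p-l}$.

Let $j_*:=\lceil p/2\rceil+1$, the first $j$ with $p+2-2j\le0$. Since $p>3$ we
have $j_*\le p$. We claim that for $1\le j\le j_*$ and small $y\ne0$
\begin{equation}\label{sing}
u_j-k_j\operatorname{sgn}(y)|y|^{p+2-2j}\in C^\infty+\Sigma^{p+3-2j},
\qquad k_j\ne0 .
\end{equation}
For $j=1$ this follows from \eqref{jets} and the form of $G(u_0)$.

Assume \eqref{sing} up to some $j<j_*$. Then $u_1,\dots,u_j\in\Sigma^0$. By the
chain rule the last term in \eqref{jets} lies in
$\Sigma^{p-j}\subset\Sigma^{p+1-2j}$. So \eqref{sing} holds for $j+1$ with
$$k_{j+1}=i(p+2-2j)(p+1-2j)k_j .$$
This is nonzero, because $j<j_*$ and $p$ is not an odd integer.

For $j=j_*$, \eqref{sing} shows that $u_{j_*}$ is unbounded or has a jump at
$y=0$. This contradicts \eqref{timereg}.\hfill$\square$

\appendix
\section{Proof of Lemma \ref{lem:kernel}}\label{app:kernel}
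We use the WKB method. We may assume that $\lambda$ is large. Put
$k:=\sqrt\tau\approx\lambda^{1/2}$, $N:=4\nu+2$ and
$$r:=ik+\sum_{j=1}^Nr_j(x)k^{-j},\qquad 2ir_1:=W,\qquad
2ir_{j+1}:=-r_j'-\sum_{l=1}^{j-1}r_lr_{j-l}.$$
The $r_j$ are polynomials in $W$ and its derivatives, and
$r'+r^2+\tau-W=O(k^{-N})$. Let $\xi:=\im r=k+O(k^{-1})$. The imaginary part of
this equation reads $\xi'+2\xi\re r=O(k^{-N})$. Hence
$$u(x):=(k/\xi(x))^{1/2}\exp\Big(i\int_y^x\xi\Big)
\qquad\text{satisfies}\qquad u'=(r+O(k^{-N-1}))u .$$
Let $F(x)$ be the matrix whose columns are $(u,\lambda^{-1/2}ru)^T$ and its
conjugate. Both $F$ and $F^{-1}$ are bounded, and $F'=\mathbb AF+O(k^{-N})$.
Gronwall's inequality for $F^{-1}U$ gives, for $|x-y|\le\lambda^\nu$,
$$U(\tau;x,y)=F(x)F(y)^{-1}+O(\lambda^{-\nu-1}).$$
With Plancherel's theorem this proves \eqref{K2}.

The entries of $F(x)F(y)^{-1}$ are sums of the exponentials
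$\exp(\pm i\int_y^x\xi)$ multiplied by symbols of order zero in $\tau$. Moreover
$|\partial_\tau^2\int_y^x\xi|\ge c\lambda^{-3/2}|x-y|$. Van der Corput's lemma
gives the $L^\infty$ bound in \eqref{K1}.

Since $\partial_\tau\mathbb A=O(\lambda^{-1/2})$ is constant, we have
$$\partial_\tau^jU(x,y)=j\int_y^xU(x,y')(\partial_\tau\mathbb A)\,
\partial_\tau^{j-1}U(y',y)\,dy' .$$
By induction,
$|\partial_\tau^j[\beta(\tau/\lambda)U]|\le
C_j(\lambda^{-1/2}\langle x-y\rangle)^j$. Therefore
$$|K(t;x,y)|\le C_j\lambda\big(\lambda^{-1/2}\langle x-y\rangle/|t|\big)^j,$$
which implies \eqref{Ktail}. The $L^1$ bound follows from
$\|K\|_1^2\le C\|K\|_2\|tK\|_2$ and Plancherel's theorem.\hfill$\square$

\section{Proof of Lemma \ref{lem:rigid}}\label{app:rigid}
We first find an open interval $I\subset J$ and $\omega\in\R$ such that
\begin{equation}\label{localstanding}
\psi(t,x)=e^{i\omega t}\psi(0,x)\qquad\text{on }\R\times I .
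\end{equation}
This is clear if $\psi=0$ on $\R\times J$. Otherwise choose $I$ on which
$a(x):=|\psi(t,x)|$ is bounded below. By \eqref{flux} the current
$\im(\bar\psi\psi_x)$ equals, on $I$, a continuous function $j(t)$ of $t$ alone,
and $\int_0^tj$ is bounded. Hence
$$\psi=a(x)e^{i(\theta(t)+j(t)Y(x))},\qquad Y':=a^{-2},$$
with $\theta$ continuous. The map $(\theta,j)\mapsto\psi\in H^{-1}(I)$ is an
immersion, and $\psi$ is Lipschitz in $H^{-1}$. So $\theta$ and $j$ are locally
Lipschitz.

Multiply the equation by $\bar\psi/a^2$ and take the real part. This gives
$$\theta'+j'Y+j^2a^{-4}=a''/a-V+f(a^2)$$
in the sense of distributions on $I$. Test with $\chi(x)$ such that $\int\chi=0$
and $\int\chi Y=1$. We get $j'=c_1j^2+c_2$ with constants $c_1,c_2$. Thus $j$ is
monotone. Its primitive is bounded on $\R$, so $j=0$. Then $\theta'$ is
constant, and \eqref{localstanding} follows.

Fix $s$ and put $w(t):=\psi(t+s)-e^{i\omega s}\psi(t)$. Then $w=0$ on
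$\R\times I$ and $|iw_t+w_{xx}|\le C|w|$. It remains to show that $w=0$. We use a
standard Carleman argument. Let $x_1\in I$ and $\Phi:=\Lambda(x_1+3-x)^2$. The
symmetric and antisymmetric parts of
$e^\Phi(i\partial_t+\partial_x^2)e^{-\Phi}$ are
$i\partial_t+\partial_x^2+\Phi'^2$ and $-2\Phi'\partial_x-\Phi''$. Their
commutator is $-4\Phi''\partial_x^2+4\Phi''\Phi'^2$. Hence, after mollification,
$$32\Lambda^3\|e^\Phi g\|_2^2\le\|e^\Phi(ig_t+g_{xx})\|_2^2$$
whenever $g$ and $ig_t+g_{xx}$ are in $L^2(\R^2)$ and $g$ is supported in
$x_1\le x\le x_1+2$.

Take $g:=1_{x>x_1}\zeta(x)w/\cosh t$, where $\zeta=1$ for $x\le x_1+1$ and
$\zeta=0$ for $x\ge x_1+2$. The right hand side is at most
$C\|e^\Phi g\|_2^2+Ce^{8\Lambda}$. Letting $\Lambda\to\infty$ we find $w=0$ for
$x_1<x<x_1+1$. Repeating the argument to the right and to the left gives
$w=0$.\hfill$\square$

\end{document}
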